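\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cX}{\mathcal X}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cP}{\mathcal P}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\tr}{tr}
\newcommand{\proofstep}[1]{\medskip\noindent\emph{#1.}\ }

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\title{Uniform log-Sobolev inequality and mass gap for the planar
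$O(N)$ linear sigma model at arbitrary coupling and large $N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the $N$-component $\varphi^4_2$ field with arbitrary coupling
constant and arbitrary real mass parameter. When $N$ exceeds a threshold
depending only on these two numbers, we prove a logarithmic Sobolev inequality
uniform in $N$, in the lattice spacing, in the volume and in the external
field. The infinite-volume continuum theory has a mass gap at every such
finite $N$. In zero field, the spectral gap of the Langevin dynamics equals the
square of the mass predicted by the $1/N$ expansion, up to $O(1/N)$.
We treat the components as mean field particles with flat-convex energy and
start from the $\Gamma_2$ argument of S.~Wang [arXiv:2408.03283]. The
one-particle Poincar\'e inequality assumed there fails here, and a multiscale
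Cram\'er--Rao inequality takes its place.
\end{abstract}

\section{Introduction and main result}

Let $0<\varepsilon\leqslant 1\leqslant L$ with $L/\varepsilon$ an integer, and
let $\Lambda=(\varepsilon\Z/L\Z)^2$. We write
$\int f=\varepsilon^2\sum_{x\in\Lambda}f(x)$, and denote by
$\langle\cdot,\cdot\rangle$, $\|\cdot\|$ and $*$ the corresponding scalar
product, norm and convolution. The symbols $\nabla$ and $\Delta$ stand for the
forward difference gradient and the lattice Laplacian, and for $s>0$ the
function $G_s$ is the convolution kernel of $(s-\Delta)^{-1}$.
Given $\lambda>0$, $\mu\in\R$ and an external field $h\colon\Lambda\to\R^N$,
the \emph{$O(N)$ linear sigma model} is the probability measure
$P\propto e^{-H(\varphi)}\dd\varphi$ on $\cX=L^2(\Lambda;\R^N)$, where
\[
H(\varphi)=\int\Bigl(\frac12|\nabla\varphi|^2+\frac\mu2|\varphi|^2
+\frac{\lambda}{4N}\bigl(|\varphi|^4-2(N+2)c_\Lambda|\varphi|^2\bigr)
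-h\cdot\varphi\Bigr)
\]
and $c_\Lambda=G_1(0)$. The Wick constant $c_\Lambda$ diverges like
$\log(1/\varepsilon)$. For $h=0$, the limit $\varepsilon\to0$ is the
$N$-component $\varphi^4_2$ measure on the torus.

Let $\E$ be the expectation under $P$ and $D$ the gradient on $\cX$. We say
that $P$ satisfies a $\gamma$-Poincar\'e inequality, respectively a
$\rho$-log-Sobolev inequality, if for all smooth bounded $F$ with bounded
derivatives,
\[
\gamma\Var F\leqslant\E\|DF\|^2,
\qquad\text{respectively}\qquad
\rho\Ent F^2\leqslant2\,\E\|DF\|^2 .
\]
These inequalities give the rates of convergence, in variance and in entropy,
of the stochastic quantization equation
$\dd\varphi_t=-DH(\varphi_t)\dd t+\sqrt2\dd B_t$; see \cite{BGL}.

For $N=1$ and $\mu$ very negative the model has two phases \cite{GJS}, so
neither inequality can hold uniformly in the volume. For large $N$, the $1/N$
expansion \cite{CJP} predicts instead that the theory is massive for
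\emph{every} $\mu$. The predicted mass $m>0$ is the unique solution of the
\emph{gap equation}
\begin{equation}\label{eq:gap}
m^2=\mu+\lambda\bigl(G_{m^2}(0)-c_\Lambda\bigr).
\end{equation}
As $\varepsilon\to0$ and $L\to\infty$, it converges to the solution $m_\infty$
of $m_\infty^2+\frac{\lambda}{4\pi}\log m_\infty^2=\mu$.
Delgadino and Smith \cite{DS} recently confirmed the prediction in the limit
$N\to\infty$, where each component becomes a massive free field on $\R^2$.
At finite $N$ and strong coupling, the results known to us require an
ultraviolet cutoff; we review them in Section~\ref{sec:comments}. We are
interested in proving the mass gap, and the functional inequalities above,
at finite $N$ and without cutoff.

Our starting point is that the components $\varphi^1,\dots,\varphi^N$ form a
mean field particle system. The quartic part of $H$ is $N$ times the value, at
their empirical measure, of the functional
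\[
\nu\longmapsto\frac\lambda4\int_\Lambda
\Bigl(\int\psi(x)^2\,\nu(\mathrm d\psi)\Bigr)^{2}\dd x ,
\]
which is convex along linear interpolations. For such \emph{flat-convex}
energies, Wang \cite{Wang}, building on \cite{GLWZ}, observed that the coupling
between particles has a favorable sign in the integrated $\Gamma_2$ formula.
What remains is a sum of one-particle $\Gamma_2$ forms, which are bounded below
by assuming a Poincar\'e inequality for one particle given the others. In our
case that conditional law is a scalar $\varphi^4$ model which may lie in its
two-phase region. We shall use only that the one-particle forms are
\emph{nonnegative}, and show that this already produces the gap equation.

\begin{thm}\label{thm:lsi}
For every $\lambda>0$ and $\mu\in\R$ there are $N_0$, $C$, $\rho>0$, depending
only on $\lambda$ and $\mu$, with the following property. For all
$N\geqslant N_0$ and all $\varepsilon$, $L$, $h$, the measure $P$ satisfies a
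$\rho$-log-Sobolev inequality, and a Poincar\'e inequality with constant
\[
\gamma\coloneqq m^2-\frac CN\geqslant\frac{m^2}2\geqslant\frac1C .
\]
\end{thm}

\begin{rem}
No smallness is imposed on $\lambda$ and no sign on $\mu$. The threshold $N_0$,
however, grows as $\mu\to-\infty$. One expects a mass gap for all $N\geqslant3$,
and we do not prove this.
\end{rem}

The second result gives the decay of correlations and shows that the constant
$\gamma$ is optimal up to $O(1/N)$.

\begin{thm}\label{thm:decay}
In the setting of Theorem~\ref{thm:lsi}, the following holds.
\begin{enumerate}
\item Let $\kappa>0$ satisfy
$\kappa_\varepsilon\coloneqq\frac2\varepsilon\sinh\frac{\kappa\varepsilon}2
<\sqrt\gamma$. Let $F$ and $F'$ depend on the restrictions of $\varphi$ to two
sets whose projections on the first axis are at distance at least $r$. Then
\begin{equation}\label{eq:decay}
|\Cov(F,F')|\leqslant\frac{e^{-\kappa r}}{\gamma-\kappa_\varepsilon^2}
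\bigl(\E\|DF\|^2\;\E\|DF'\|^2\bigr)^{1/2}.
\end{equation}
\item If $h=0$, the best Poincar\'e constant of $P$ is at most $m^2+C'/N$, where
$C'$ depends only on $\lambda$ and $\mu$.
\end{enumerate}
\end{thm}

To pass to the continuum, regard $\varphi$ as a periodic function on $\R^2$,
constant on lattice cells. A \emph{cylinder function} is a $C^1_{\mathrm b}$
function of finitely many pairings of $\varphi$ with elements of
$C^\infty_{\mathrm c}(\R^2;\R^N)$.

\begin{cor}\label{cor:continuum}
Let $h=0$ and fix $N\geqslant N_0$. The measures $P$ are tight on the space of
tempered distributions. Every limit point as $\varepsilon\to0$ and
$L\to\infty$, in any order, satisfies the $\rho$-log-Sobolev inequality for
cylinder functions. It also satisfies \eqref{eq:decay} for cylinder functions,
with $\gamma_\infty=m_\infty^2-C/N>0$ in place of $\gamma$ and any
$\kappa<\sqrt{\gamma_\infty}$ in place of $\kappa_\varepsilon$.
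\end{cor}

Sections~\ref{sec:lsi} and~\ref{sec:decay} contain the proofs.
Section~\ref{sec:comments} compares the results with earlier work.

\section{Proof of Theorem~\ref{thm:lsi}}\label{sec:lsi}

The last step of the proof requires estimates that are uniform when $\mu$
increases. We therefore fix $\lambda>0$ and $\mu_0\in\R$, and allow any
$\mu\geqslant\mu_0$. In this section $C$ denotes positive constants depending
only on $\lambda$ and $\mu_0$. There are seven steps.

\proofstep{Step 1: The Green function}
Put $g=G_{m^2}$. We write $g_{\leqslant k}=g_0+\dots+g_k$ and
$g_{<k}=g_{\leqslant k}-g_k$ for the partial sums of the following
decomposition.

\begin{lem}\label{lem:green}
We have $m\geqslant1/C$ and $|m^2-\mu|\leqslant C\log(2+m^2)$. Moreover $g$ is a
finite sum $\sum_{k\geqslant0}g_k$ of real functions with
\[
\|g_k\|\leqslant\frac{C2^{-k}}m,\qquad
\|g_{\leqslant k}\|\leqslant\|g\|\leqslant\frac Cm,\qquad
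\|\nabla g_{\leqslant k}\|^2\leqslant C(k+1).
\]
\end{lem}

\begin{proof}
We have $G_s(x)=L^{-2}\sum_pe^{ip\cdot x}(\omega(p)+s)^{-1}$, where $p$ runs over
$\frac{2\pi}L\Z^2\cap(-\frac\pi\varepsilon,\frac\pi\varepsilon]^2$ and
$4|p|^2/\pi^2\leqslant\omega(p)\leqslant|p|^2$. In particular
$\partial_sG_s(0)=-\|G_s\|^2$. Since $G_s$ is the periodization of the positive
Green function of $\varepsilon\Z^2$, for $s\leqslant1$ we get
\[
\|G_s\|^2\geqslant\frac1{4\pi^2}\int_{|p|\leqslant\pi}
\frac{\dd p}{(|p|^2+s)^2}\geqslant\frac1{20s}.
\]
If $m\leqslant1$, then \eqref{eq:gap} gives
$1\geqslant\mu_0+\frac\lambda{20}\log m^{-2}$. Hence $m^2\geqslant s_0$ in all
cases, for some $s_0\in(0,1]$ depending only on $\lambda$ and $\mu_0$.

For $s\geqslant s_0$, split $G_s$ according to the Fourier shells
$4^ks\leqslant\omega+s<4^{k+1}s$. The $k$-th shell has at most $CL^24^ks$
points, so the $k$-th piece has squared norm at most $C4^{-k}/s$, and its
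gradient has squared norm at most $C$. The pieces are orthogonal, which gives
the three bounds for $s=m^2$. Finally, integrating $\|G_s\|^2\leqslant C/s$
between $1$ and $m^2$ bounds $|m^2-\mu|$.
\end{proof}

\proofstep{Step 2: The $\Gamma_2$ forms}
A \emph{vector field} is a smooth map $U\colon\cX\to\cX$ that is bounded with
bounded derivatives. Its value at $y\in\Lambda$ is $U(y)\in\R^N$, and we write
$\partial_UF=\langle U,DF\rangle$. The divergence
$\delta U=\langle U,DH\rangle-\tr DU$ satisfies
\begin{equation}\label{eq:ibp}
\E[F\,\delta U]=\E[\partial_UF].
\end{equation}
Two integrations by parts give the usual identity
\begin{equation}\label{eq:bochner}
\E(\delta U)^2=\E\,D^2H(U,U)+\E\tr(DU\circ DU).
\end{equation}
The Hessian does not involve $h$. It reads
\begin{equation}\label{eq:hess}
D^2H(U,U)=\int|\nabla U|^2+\mu|U|^2
+\lambda\Bigl(\frac{|\varphi|^2}N-c_\Lambda\Bigr)|U|^2
+\frac{2\lambda}N\bigl((\varphi\cdot U)^2-c_\Lambda|U|^2\bigr).
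\end{equation}
Let $e_1,\dots,e_N$ be the canonical basis of $\R^N$ and $D_a$ the gradient with
respect to $\varphi^a$. Define the full and the one-particle $\Gamma_2$ forms by
\begin{align*}
Q_0(U)&=\E\,D^2H(U,U)+\E\|DU\|_\HS^2,\\
Q_a(U)&=\E\,D^2H(U,U)+\E\|D_aU\|_\HS^2,\qquad1\leqslant a\leqslant N,
\end{align*}
where $Q_a$ is only applied to fields $U=ue_a$ with $u$ scalar. For such a field
the trace in \eqref{eq:bochner} involves only $D_aU$. Thus
\begin{equation}\label{eq:positive}
0\leqslant\E(\delta U)^2\leqslant Q_a(U),\qquad0\leqslant a\leqslant N .
\end{equation}
Our main estimate is proved in Steps 3 to 6.

\begin{prop}\label{prop:main}
There is $N_0=N_0(\lambda,\mu_0)$ such that for $N\geqslant N_0$ and every
compactly supported vector field $v$,
\[
Q_0(v)\geqslant\Bigl(m^2-\frac{C\log(2+m^2)}N\Bigr)\E\|v\|^2
+\frac1C\,\E\|\nabla v\|^2 .
\]
\end{prop}

\proofstep{Step 3: Test fields}
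Fix $v$. For $\tau>0$ put $w(y)=(|v(y)|^2+\tau^2)^{1/2}$. Below, $o(1)$ denotes
a quantity that vanishes as $\tau\to0$ with everything else fixed. Let
$J(y)^2=\sum_{a=1}^N\|Dv^a(y)\|^2$. Then $\|Dw(y)\|\leqslant J(y)$ and
$\|\nabla w\|\leqslant\|\nabla v\|$. Set
\begin{gather*}
\cW=\E\|w\|^2,\qquad\cS=\E\|\nabla v\|^2,\qquad
\cD=\E\int J^2=\E\|Dv\|_\HS^2,\\
\cQ=Q_0(v),\qquad\bar\cQ=\frac1N\sum_{a=1}^NQ_a(we_a),\\
\cP_1=\E\int\Bigl(\frac{|\varphi|^2}N-c_\Lambda\Bigr)w^2,\qquad
\cP_2=\E\int\bigl((\varphi\cdot v)^2-c_\Lambda|v|^2\bigr).
\end{gather*}
The first five quantities are nonnegative. By \eqref{eq:hess},
\begin{align}
\cQ&=\cD+\cS+\mu\cW+\lambda\cP_1+\frac{2\lambda}N\cP_2+o(1),\label{eq:Q}\\
\bar\cQ&\leqslant\frac{\cD}N+\cS+\mu\cW+\Bigl(1+\frac2N\Bigr)\lambda\cP_1 .
\label{eq:Qbar}
\end{align}
We have to bound $\cP_1$ and $\cP_2$ from below. In other words, we must show
that the field fluctuates enough to compensate the divergent constant
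$c_\Lambda$.

By Lemma~\ref{lem:green} there is $A=A(\lambda,\mu_0)\geqslant1$ with
$\lambda\|g\|^2\leqslant A$. Put $\eta=1/(2\sqrt A)$ and $M=e^{2/\eta}$. Choose
a smooth $\alpha\colon\R\to[0,\pi/2]$ with $|\alpha'|\leqslant\eta$, equal to
$0$ on $(-\infty,0]$ and to $\pi/2$ on $[2/\eta,\infty)$. For $x,y\in\Lambda$
let
\[
\alpha_x(y)=\alpha\Bigl(\log\frac{w(y)}{w(x)}\Bigr).
\]
Then $\alpha_x(x)=0$. Where $w(y)\geqslant Mw(x)$, both $\cos\alpha_x(y)$ and
$D\alpha_x(y)$ vanish.

Let $z_0=v$ and $z_a=we_a$ for $1\leqslant a\leqslant N$, so that
$|z_a|\leqslant w$ in all cases. For a deterministic $f\colon\Lambda\to\R$ and a
base point $x$, which we omit from the notation, define
\[
X_a[f](y)=f(x-y)\cos\alpha_x(y)\,\frac{z_a(y)}{w(x)},\qquad
Y_a[f]=\delta\bigl(w(x)X_a[f]\bigr).
\]
Both are linear in $f$. The chain rule gives, for $0\leqslant a\leqslant N$,
\begin{equation}\label{eq:X}
\|X_a[f]\|\leqslant M\|f\|,\qquad
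w(x)\,\|DX_a[f]\|_\HS\leqslant3M\,J_f(x),
\end{equation}
where $J_f(x)^2=\int f(x-y)^2\bigl(J(x)^2+J(y)^2\bigr)\dd y$. Note that
$\E\int J_f^2=2\|f\|^2\cD$.

\begin{lem}\label{lem:div}
For every $f$,
\begin{align*}
\cY_0[f]\coloneqq\int\E\,Y_0[f]^2\dd x
&\leqslant\|\nabla f\|^2\cW+\|f\|^2\bigl(\cQ+\eta^2\cS+C\cD\bigr),\\
\bar\cY[f]\coloneqq\frac1N\sum_{a=1}^N\int\E\,Y_a[f]^2\dd x
&\leqslant\|\nabla f\|^2\cW+\|f\|^2\bigl(\bar\cQ+\eta^2\cS+C\cD/N\bigr).
\end{align*}
\end{lem}

\begin{proof}
We apply the IMS localization formula \cite{CFKS} twice. Fix $a$ and write
$u_x=f(x-\cdot)z_a$. By \eqref{eq:positive},
\[
\E\,Y_a[f]^2\leqslant Q_a(u_x\cos\alpha_x)+Q_a(u_x\sin\alpha_x).
\]
The terms of \eqref{eq:hess} other than the gradient are pointwise in $y$, so
they recombine exactly. The right side therefore equals $Q_a(u_x)$ plus two
errors.

The first error comes from the spatial gradient. An edge $\{y,y'\}$ contributes
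the expectation of
\[
2u_x(y)\cdot u_x(y')\bigl(1-\cos(\alpha_x(y)-\alpha_x(y'))\bigr)
\leqslant\eta^2|f(x-y)f(x-y')|\,\bigl(w(y)-w(y')\bigr)^2,
\]
where we used $\sqrt{st}\,|\log s-\log t|\leqslant|s-t|$. After summation over
the edges and integration in $x$, this error is at most $\eta^2\|f\|^2\cS$.

For $a=0$ the second error is $\E\int|u_x(y)|^2\|D\alpha_x(y)\|^2\dd y$. Its
integrand is at most
\[
2f(x-y)^2\bigl(\|Dw(y)\|^2+M^2\|Dw(x)\|^2\bigr),
\]
so its integral in $x$ is at most $C\|f\|^2\cD$. For $a\geqslant1$ the same
bound on the integrand holds with $D_a$ in place of $D$. Hence the \emph{sum}
over $a\geqslant1$ of these errors is also at most $C\|f\|^2\cD$.

It remains to integrate $Q_a(u_x)$ in $x$. For an edge $\{y,y'\}$ in the
direction $i$,
\[
\int|u_x(y)-u_x(y')|^2\dd x
=\|f\|^2|z_a(y)-z_a(y')|^2+\varepsilon^2\|\nabla_if\|^2\,z_a(y)\cdot z_a(y').
\]
All other terms of $Q_a$ are simply multiplied by $\|f\|^2$. By Cauchy--Schwarz,
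\[
\int Q_a(u_x)\dd x\leqslant\|f\|^2Q_a(z_a)+\|\nabla f\|^2\cW .\qedhere
\]
\end{proof}

\proofstep{Step 4: Cram\'er--Rao inequality}
Let $\theta\in[2,3+4A]$ be a weight, to be chosen in Step 6. The constants below
do not depend on it. For $0\leqslant a\leqslant N$ put
$F_a=\varphi(x)\cdot z_a(x)$, so that $F_a=w(x)\varphi^a(x)$ when
$a\geqslant1$. Since $\alpha_x(x)=0$, formula \eqref{eq:ibp} yields
\begin{align*}
\E\bigl[F_aY_a[g]\bigr]&=g(0)\,\E w(x)^2
+\E\bigl[F_a\,\partial_{X_a[g]}w(x)\bigr],\qquad a\geqslant1,\\
\E\bigl[F_0Y_0[g]\bigr]&=g(0)\,\E|v(x)|^2
+\sum_{a=1}^N\E\bigl[F_a\,\partial_{X_0[g]}v^a(x)\bigr].
\end{align*}
For $a\geqslant1$ define
\[
\xi_a[f]=\partial_{X_a[f]}w(x)+\theta\,\partial_{X_0[f]}v^a(x).
\]
The field $X_a[f]$ is parallel to $e_a$ when $a\geqslant1$. With \eqref{eq:X},
this gives
\begin{equation}\label{eq:xi}
\begin{gathered}
\sum_{a=1}^N\Bigl(\bigl(\partial_{X_a[f]}w(x)\bigr)^2+\xi_a[f]^2\Bigr)
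\leqslant C\|f\|^2J(x)^2,\\
\Bigl|\sum_{a=1}^N\partial_{X_a[f]}v^a(x)\Bigr|\leqslant C\sqrt N\,\|f\|J(x).
\end{gathered}
\end{equation}

Write $Y_a=Y_a[g]$ and $\xi_a=\xi_a[g]$. We use the elementary inequalities
\[
F_0^2\geqslant2F_0Y_0-Y_0^2,\qquad
F_a^2\geqslant2F_aY_a-Y_a^2-2F_a\xi_a+2Y_a\xi_a-\xi_a^2,
\]
the second being $(F_a-Y_a+\xi_a)^2\geqslant0$. Add $\theta$ times the first to
the sum over $a\geqslant1$ of the second, and take expectations. The terms
$\E[F_a\xi_a]$ cancel. Integrating in $x$ and dividing by $N$, we obtain
\begin{multline}\label{eq:CR}
\cP_1+\frac\theta N\cP_2\geqslant
\Bigl(1+\frac\theta N\Bigr)\bigl(2g(0)-c_\Lambda\bigr)\cW\\
-\bar\cY[g]-\frac\theta N\cY_0[g]-\frac{C\cD}{Nm^2}+2\cT+o(1),
\end{multline}
where
\[
\cT=\frac1N\sum_{a=1}^N\int\E\bigl[Y_a[g]\,\xi_a[g]\bigr]\dd x .
\]

\proofstep{Step 5: The cross term}
A direct estimate of $\cT$ would lose the factor $\|\nabla g\|$, which diverges
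as $\varepsilon\to0$. We avoid this by arranging that the derivative of $v$ is
always taken along the higher of two frequencies. By bilinearity,
\begin{equation}\label{eq:split}
Y_a[g]\,\xi_a[g]=\sum_k\Bigl(Y_a[g_{\leqslant k}]\,\xi_a[g_k]
+Y_a[g_k]\,\xi_a[g_{<k}]\Bigr).
\end{equation}
The first product is already in the desired order. For the second, note that
by \eqref{eq:ibp}, for vector fields $X,X'$ and a function $u$,
\[
\E\bigl[\delta(w(x)X)\,\partial_{X'}u\bigr]
=\E\bigl[\delta(w(x)X')\,\partial_Xu\bigr]
+\E\bigl[w(x)\,\partial_{[X,X']}u\bigr],
\]
where $[X,X']=\partial_XX'-\partial_{X'}X$. With
$B_{ab}=\bigl[X_a[g_k],X_b[g_{<k}]\bigr]$, it follows that
\begin{align}
\E\bigl[Y_a[g_k]\,\xi_a[g_{<k}]\bigr]
={}&\E\bigl[Y_a[g_{<k}]\,\partial_{X_a[g_k]}w(x)\bigr]
+\theta\,\E\bigl[Y_0[g_{<k}]\,\partial_{X_a[g_k]}v^a(x)\bigr]\notag\\
&+\E\bigl[w(x)\bigl(\partial_{B_{aa}}w(x)
+\theta\,\partial_{B_{a0}}v^a(x)\bigr)\bigr].\label{eq:swap}
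\end{align}
By \eqref{eq:X},
\[
w(x)\|B_{ab}\|\leqslant
C\bigl(\|g_k\|J_{g_{<k}}(x)+\|g_{<k}\|J_{g_k}(x)\bigr).
\]
The field $B_{aa}$ is parallel to $e_a$, and
\[
\sum_{a=1}^N\bigl(\|D_aw(x)\|+\|Dv^a(x)\|\bigr)\leqslant2\sqrt N\,J(x).
\]
Thus the last term of \eqref{eq:swap}, summed over $a$ and integrated in $x$, is
at most $C\sqrt N\|g_k\|\|g\|\cD$ in absolute value. We bound the remaining terms
of \eqref{eq:split} and \eqref{eq:swap} by Cauchy--Schwarz and \eqref{eq:xi}.
The result is
\[
|\cT|\leqslant\frac{C\cD^{1/2}}{\sqrt N}\sum_k\|g_k\|
\Bigl(\bar\cY[g_{\leqslant k}]+\bar\cY[g_{<k}]+\cY_0[g_{<k}]
+\|g\|^2\cD\Bigr)^{1/2}.
\]
By Lemmas~\ref{lem:green} and~\ref{lem:div}, the expression under the square
root is at most $C(k+1)\Sigma$, where $\Sigma=\cW+\cS+\cD+\cQ+\bar\cQ$. Since
$\sum_k2^{-k}\sqrt{k+1}<\infty$, we conclude that
\begin{equation}\label{eq:T}
2\lambda|\cT|\leqslant\frac{C}{m\sqrt N}\,(\cD\Sigma)^{1/2}
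\leqslant\frac\cD4+\frac{C\,\Sigma}{Nm^2}.
\end{equation}

\proofstep{Step 6: Closing the estimate}
We have $\|\nabla g\|^2=g(0)-m^2\|g\|^2$. By the gap equation \eqref{eq:gap},
\[
\lambda\bigl(2g(0)-c_\Lambda-\|\nabla g\|^2\bigr)
=m^2-\mu+\lambda m^2\|g\|^2\eqqcolon R,
\]
and $|R|\leqslant C\log(2+m^2)$ by Lemma~\ref{lem:green}. Multiply \eqref{eq:CR}
by $\lambda$ and insert Lemma~\ref{lem:div} and \eqref{eq:T}. Using
$\lambda\|g\|^2\eta^2\leqslant1/4$, we get
\begin{equation}\label{eq:lower}
\lambda\cP_1+\frac{\theta\lambda}N\cP_2\geqslant
\Bigl(1+\frac\theta N\Bigr)R\,\cW-\lambda\|g\|^2\bar\cQ
-\frac{\cS+\cD}4-\zeta\Sigma+o(1).
\end{equation}
Here $\zeta=C_1/(Nm^2)$, with a constant $C_1$ independent of $\theta$. Take
$N_0\geqslant2$ so large that $\zeta\leqslant1/4$, and set
\[
\Gamma=\lambda\|g\|^2+\zeta,\qquad
K=1+\Bigl(1+\frac2N\Bigr)\Gamma,\qquad\theta=2K .
\]
Then $\theta\in[2,3+4A]$, as required.

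The coefficient of $\bar\cQ$ in \eqref{eq:lower} is $-\Gamma$. Replace $\bar\cQ$
by its upper bound \eqref{eq:Qbar} and move the resulting multiple of $\cP_1$ to
the left. By our choice of $\theta$, the left side becomes
$K(\lambda\cP_1+\frac{2\lambda}N\cP_2)$. By \eqref{eq:Q} this equals
$K(\cQ-\cD-\cS-\mu\cW)+o(1)$. Since $K-\Gamma\geqslant1$, rearranging gives
\[
(K+\zeta)\cQ\geqslant\frac{\cD+\cS}2
+\Bigl((K-\Gamma)\mu+\Bigl(1+\frac\theta N\Bigr)R-\zeta\Bigr)\cW+o(1).
\]
Lemma~\ref{lem:green} gives $\Gamma\leqslant C/m^2$ and $|\mu|\leqslant Cm^2$,
so $(K-\Gamma)\mu=\mu+O(1/N)$. The coefficient of $\cW$ is therefore at least
\[
m^2+\lambda m^2\|g\|^2-\frac{C\log(2+m^2)}N
\geqslant(K+\zeta)m^2-\frac{C\log(2+m^2)}N,
\]
with a larger $C$ on the right. Divide by $K+\zeta\in[1,C]$ and let $\tau\to0$.
This proves Proposition~\ref{prop:main}.

Increase $N_0$ so that the coefficient of $\E\|v\|^2$ in the proposition is at
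least $m^2/2$ for all $\mu\geqslant\mu_0$. We now use the Helffer--Sj\"ostrand
formula \cite{HS,Helffer}. Let $\mathcal A$ be the self-adjoint operator on
$L^2(P;\cX)$ associated with the closure of $Q_0$ on compactly supported fields.
The formula states that, if $\mathcal A$ is bounded below by a positive constant,
then
\begin{equation}\label{eq:HS}
\Cov(F,F')=\E\langle DF,\mathcal A^{-1}DF'\rangle,\qquad F,F'\in H^1(P).
\end{equation}
Proposition~\ref{prop:main} thus gives a Poincar\'e inequality with constant
$m^2-C\log(2+m^2)/N$. Since $m^2\leqslant\max(1,\mu)$, taking $\mu_0=\mu$ proves
the Poincar\'e inequality of Theorem~\ref{thm:lsi}. The proposition also gives
$\mathcal A\geqslant(1-\Delta)/C$, whence
\begin{equation}\label{eq:BL}
\Var F\leqslant C\,\E\langle DF,G_1*DF\rangle .
\end{equation}

\proofstep{Step 7: From Poincar\'e to log-Sobolev}
Here we follow the method of \cite{BB,BD}, in the stochastic localization form
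of \cite{CE}. Take $\mu_0=\mu$. Let $\gamma(t)$ be the Poincar\'e constant just
obtained for the mass parameter $\mu+t$, where $t\geqslant0$. It is valid for
every external field, with the same $N_0$. By Lemma~\ref{lem:green},
\[
\gamma(t)\geqslant\max\bigl(1/C,\;t-C\log(2+t)\bigr),
\]
and consequently
\begin{equation}\label{eq:integral}
\int_0^T\frac{\dd t}{\gamma(t)}\leqslant\log T+C,\qquad T\geqslant1 .
\end{equation}

Let $\Phi$ have law $P$, and let $B$ be an independent standard Brownian motion
in $\cX$. The conditional law $P_t$ of $\Phi$ given $(s\Phi+B_s)_{s\leqslant t}$
is our model with mass parameter $\mu+t$ and external field $h+t\Phi+B_t$. Every
exponential tilt of $P_t$ is again such a model, so its covariance operator is
at most $1/\gamma(t)$. The logarithmic Laplace transform of $P_t$ therefore has
Hessian at most $1/\gamma(t)$. By the entropy inequality, for every positive
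bounded $f$,
\begin{equation}\label{eq:stability}
\frac{\|\Cov_{P_t}(f,\varphi)\|^2}{P_t[f]}
\leqslant\frac2{\gamma(t)}\Ent_{P_t}f .
\end{equation}

By approximation, we may assume that $f=F^2$ lies between two positive
constants. The process $P_t[f]$ is a martingale whose quadratic variation has
density $\|\Cov_{P_t}(f,\varphi)\|^2$. Let $\mathcal E(t)$ be the expectation of
$\Ent_{P_t}f$. It\^o's formula and \eqref{eq:stability} give
$\mathcal E'(t)\geqslant-\mathcal E(t)/\gamma(t)$. By \eqref{eq:integral},
\[
\Ent_Pf=\mathcal E(0)\leqslant CT\,\mathcal E(T),\qquad T\geqslant1 .
\]
Set $T_0=\lambda(1+2/N)c_\Lambda-\mu$. By \eqref{eq:hess}, the Hamiltonian of
$P_T$ has Hessian at least $T-T_0$. For $T>T_0$, the Bakry--\'Emery criterion
and the fact that $P_T$ averages to $P$ yield
\[
\mathcal E(T)\leqslant\frac2{T-T_0}\,\E\|DF\|^2 .
\]
Letting $T\to\infty$ removes the dependence on $T_0$, and we obtain
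$\Ent F^2\leqslant C\,\E\|DF\|^2$. \qed

\section{Proof of Theorem~\ref{thm:decay}}\label{sec:decay}

Constants now depend on $\lambda$ and $\mu$ only.

\proofstep{Step 1: Decay of correlations}
We use the standard exponential weight argument. Let $I$ be the projection on
the first axis of the set on which $F'$ depends. Put
$\chi(x)=\exp(\kappa\operatorname{dist}(x_1,I))$ and $v=\mathcal A^{-1}DF'$.
Multiplication by $\chi$ preserves the form domain of $\mathcal A$. For an edge
$\{y,y'\}$,
\begin{multline*}
\bigl(v(y)-v(y')\bigr)\cdot\bigl((\chi^2v)(y)-(\chi^2v)(y')\bigr)\\
=|(\chi v)(y)-(\chi v)(y')|^2-\bigl(\chi(y)-\chi(y')\bigr)^2v(y)\cdot v(y').
\end{multline*}
The factor $(\chi(y)-\chi(y'))^2$ vanishes on edges in the second direction. On
the other edges it is at most
$\varepsilon^2\kappa_\varepsilon^2\chi(y)\chi(y')$. Since $\chi DF'=DF'$, we get
\[
\E\langle DF',\chi v\rangle=Q_0(v,\chi^2v)
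\geqslant Q_0(\chi v)-\kappa_\varepsilon^2\,\E\|\chi v\|^2
\geqslant(\gamma-\kappa_\varepsilon^2)\,\E\|\chi v\|^2 .
\]
Hence $\E\|\chi v\|^2\leqslant(\gamma-\kappa_\varepsilon^2)^{-2}\E\|DF'\|^2$. By
\eqref{eq:HS} we have $\Cov(F,F')=\E\langle\chi^{-1}DF,\chi v\rangle$, and
$\chi\geqslant e^{\kappa r}$ on the support of $DF$. This proves
\eqref{eq:decay}.

\proofstep{Step 2: Optimality}
Let $h=0$, so that $P$ is invariant under translations and under $O(N)$. Put
\[
\sigma=\E\,\varphi^1(0)^2,\qquad
s=\mu+\lambda\Bigl(1+\frac2N\Bigr)(\sigma-c_\Lambda).
\]
For deterministic $f$, formulas \eqref{eq:bochner} and \eqref{eq:hess} give
\begin{equation}\label{eq:det}
\E\bigl(\delta(fe_1)\bigr)^2=\langle f,(s-\Delta)f\rangle .
\end{equation}
Take $f=1$ and $F=\int\varphi^1$. Then $\E[F\,\delta(e_1)]=L^2=\|DF\|^2$, so
$\Var F\geqslant L^2/s$ by Cauchy--Schwarz. The best Poincar\'e constant is thus
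at most $s$. It remains to bound $s$, and we may assume $s\geqslant m^2$.

Let $V=\mu+\frac\lambda N(|\varphi|^2-(N+2)c_\Lambda)$. We have
\[
\delta(G_se_1)=\varphi^1(0)+Z,\qquad Z=\langle G_s,(V-s)\varphi^1\rangle,
\]
and $Z$ is centered. By \eqref{eq:ibp} and \eqref{eq:det},
\[
\E Z^2=\E\bigl(\delta(G_se_1)-\varphi^1(0)\bigr)^2=\sigma-G_s(0).
\]
Moreover $DZ=G_sW$, the pointwise product of $G_s$ with the field
\[
W=(V-s)e_1+\frac{2\lambda}N\varphi^1\varphi,
\]
which is centered by the definition of $s$.

We apply \eqref{eq:BL} three times. Write $\preceq$ for the order of quadratic
forms on kernels. By the Schur product theorem, this order is preserved under
pointwise multiplication by $G_1(x-y)$. First, linear functions give
$\E\,\varphi^a(x)\varphi^a(y)\preceq CG_1(x-y)$. Next,
\[
D_a\langle f,W^b\rangle=\frac{2\lambda}Nf\,
\bigl(\mathbf 1_{b=1}\varphi^a+\mathbf 1_{a=1}\varphi^b
+\mathbf 1_{a=b}\varphi^1\bigr).
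\]
Summing over $a$ and $b$ gives $\E\,W(x)\cdot W(y)\preceq CN^{-1}G_1(x-y)^2$.
Finally,
\[
\E Z^2\leqslant\frac CN\iint G_s(x)G_1(x-y)^3G_s(y)\dd x\dd y
\leqslant\frac CN\|G_s\|^2\int G_1^3\leqslant\frac CN .
\]
The last inequality uses $\|G_s\|\leqslant\|g\|\leqslant C$ and the
Hausdorff--Young bound
$\int G_1^3\leqslant\bigl(L^{-2}\sum_p(1+\omega(p))^{-3/2}\bigr)^2\leqslant C$.
Hence $\sigma\leqslant G_{m^2}(0)+C/N$, and \eqref{eq:gap} yields
\[
s\leqslant\mu+\Bigl(1+\frac2N\Bigr)(m^2-\mu)+\frac CN
\leqslant m^2+\frac{C'}N .
\]
This completes the proof. \qed

\begin{proof}[Proof of Corollary~\ref{cor:continuum}]
The field is centered. By the Poincar\'e inequality, the variance of its pairing
with a Schwartz function is bounded by the square of a fixed Schwartz seminorm,
uniformly in $\varepsilon$ and $L$. This gives tightness. For each $s>0$, the
Riemann sum $G_s(0)-G_1(0)$ converges to $-(\log s)/(4\pi)$, so $m\to m_\infty$
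by monotonicity in $s$. For large $L$, the lattice gradient of a cylinder
function is the cell average of its continuum gradient, and so has smaller norm.
The inequalities then involve only expectations of bounded continuous
functions, and they pass to the limit.
\end{proof}

\section{Additional comments}\label{sec:comments}

\subsubsection*{Flat-convex criteria}

The theorem of \cite{Wang} and its later refinements \cite{CNZ,Monmarche}
assume bounds on the second derivative of the energy, together with uniform
one-particle functional inequalities or a convex confinement. These hypotheses
are not available for $H$ uniformly in $\varepsilon$ and $L$. What we take from
\cite{Wang} is the organization of the $\Gamma_2$ formula. The term
$(\varphi\cdot v)^2$ in \eqref{eq:hess} is the term of positive type that is
discarded there, and the $Q_a$ are the conditional forms used there. At fixed
$\varepsilon$ we could also discard this term, at the price
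$2\lambda c_\Lambda/N$. In the continuum it must be kept to cancel its own Wick
constant, which is the role of the test field $X_0$. Putting the annihilation
operator on the highest frequency, as in Step 5, is in the spirit of the
$N_\tau$ estimates of constructive field theory \cite{GJ}.

\subsubsection*{Mass generation at large $N$}

Kupiainen proved a mass gap for the lattice spin $O(N)$ model at large $N$
throughout the disordered phase of the spherical model \cite{Kup1}, and studied
the $1/N$ expansion of the vacuum energy of the continuum model \cite{Kup2}.
Kopper \cite{Kopper} proved mass generation at large finite $N$ for a planar
sigma model with an ultraviolet cutoff. Without cutoff, Shen, Smith, Zhu and Zhu
\cite{SSZZ} identified the limit $N\to\infty$ of the measure on a torus for
large $\mu$. Delgadino and Smith \cite{DS} removed the restriction on the
parameters and treated the whole plane. Convergence as $N\to\infty$ does not
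control the long-distance behavior at a given $N$, which is what
Corollary~\ref{cor:continuum} provides.

\subsubsection*{The planar spin model}

Exponential decay at all temperatures for the planar spin $O(N)$ model was
recently established in \cite{OpenAI} for all $N\geqslant3$; see also
\cite{DHY}. The bound of \cite{OpenAI} is uniform over bounded edge strengths.
Conditionally on $|\varphi|$, our measure is a spin model with edge strengths
$|\varphi(x)||\varphi(y)|$. These are of order $N\log(1/\varepsilon)$, so that
bound does not give a mass in the continuum limit. It also does not concern the
dynamics.

\subsubsection*{Log-Sobolev inequalities for Euclidean fields}

For $N=1$, Bauerschmidt and Dagallier \cite{BD} proved a uniform log-Sobolev
inequality for the $\varphi^4_2$ and $\varphi^4_3$ measures whenever the
susceptibility is bounded. They control the covariance in an arbitrary external
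field by the correlation inequality of Ding, Song and Sun \cite{DSS} for scalar
spins. Proposition~\ref{prop:main} and Theorem~\ref{thm:decay} supply a
substitute at large $N$. Up to $O(1/N)$, no external field lowers the spectral
gap below its zero-field value. No correlation inequality, reflection positivity
or cluster expansion is used.

\subsubsection*{Other dimensions}

In the proof of Theorem~\ref{thm:lsi}, the dimension enters only through
Lemma~\ref{lem:green}. On the unit lattice in any dimension, that lemma holds
with the trivial decomposition $g=g_0$ as soon as $m$ is bounded below uniformly
in $L$. The theorem therefore also holds for the lattice $|\varphi|^4$ model
throughout the massive phase of its large-$N$ limit. In the three-dimensional
continuum limit, the sum $\sum_k\|g_k\|\|\nabla g_{\leqslant k}\|$ of Step 5
diverges logarithmically. This matches the additional mass counterterm of
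$\varphi^4_3$, and we have no result in that case.

\begin{thebibliography}{99}

\bibitem{BGL} D.~Bakry, I.~Gentil and M.~Ledoux.
\emph{Analysis and Geometry of Markov Diffusion Operators}. Springer, 2014.

\bibitem{BB} R.~Bauerschmidt and T.~Bodineau.
Log-Sobolev inequality for the continuum sine-Gordon model.
\emph{Comm. Pure Appl. Math.}, 74(10):2064--2113, 2021.

\bibitem{BD} R.~Bauerschmidt and B.~Dagallier.
Log-Sobolev inequality for the $\varphi^4_2$ and $\varphi^4_3$ measures.
\emph{Comm. Pure Appl. Math.}, 77(5):2579--2612, 2024.

\bibitem{CE} Y.~Chen and R.~Eldan.
Localization schemes: a framework for proving mixing bounds for Markov chains.
arXiv:2203.04163.

\bibitem{CNZ} S.~Chewi, A.~Nitanda and M.~S. Zhang.
Uniform-in-$N$ log-Sobolev inequality for the mean-field Langevin dynamics with
convex energy. arXiv:2409.10440.

\bibitem{CJP} S.~Coleman, R.~Jackiw and H.~D. Politzer.
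Spontaneous symmetry breaking in the $O(N)$ model for large $N$.
\emph{Phys. Rev. D}, 10:2491--2499, 1974.

\bibitem{CFKS} H.~L. Cycon, R.~G. Froese, W.~Kirsch and B.~Simon.
\emph{Schr\"odinger Operators}. Springer, 1987.

\bibitem{DS} M.~G. Delgadino and S.~A. Smith.
Mass generation for the two dimensional $O(N)$ linear sigma model in the large
$N$ limit. arXiv:2601.19630.

\bibitem{DHY} J.~Ding, F.~Huang and P.~Yang.
Exponential decay for the two-dimensional Heisenberg model. arXiv:2611.04908.

\bibitem{DSS} J.~Ding, J.~Song and R.~Sun.
A new correlation inequality for Ising models with external fields.
\emph{Probab. Theory Related Fields}, 186:477--492, 2023.

\bibitem{GJ} J.~Glimm and A.~Jaffe.
\emph{Quantum Field Theory and Statistical Mechanics: Expositions}.
Birkh\"auser, 1985.

\bibitem{GJS} J.~Glimm, A.~Jaffe and T.~Spencer.
Phase transitions for $\varphi^4_2$ quantum fields.
\emph{Comm. Math. Phys.}, 45:203--216, 1975.

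\bibitem{GLWZ} A.~Guillin, W.~Liu, L.~Wu and C.~Zhang.
Uniform Poincar\'e and logarithmic Sobolev inequalities for mean field particle
systems. \emph{Ann. Appl. Probab.}, 32(3):1590--1614, 2022.

\bibitem{Helffer} B.~Helffer.
\emph{Semiclassical Analysis, Witten Laplacians, and Statistical Mechanics}.
World Scientific, 2002.

\bibitem{HS} B.~Helffer and J.~Sj\"ostrand.
On the correlation for Kac-like models in the convex case.
\emph{J. Stat. Phys.}, 74:349--409, 1994.

\bibitem{Kopper} C.~Kopper.
Mass generation in the large $N$-nonlinear $\sigma$-model.
\emph{Comm. Math. Phys.}, 202:89--126, 1999.

\bibitem{Kup1} A.~Kupiainen.
On the $1/n$ expansion. \emph{Comm. Math. Phys.}, 73:273--294, 1980.

\bibitem{Kup2} A.~Kupiainen.
$1/n$ expansion for a quantum field model.
\emph{Comm. Math. Phys.}, 74:199--222, 1980.

\bibitem{Monmarche} P.~Monmarch\'e.
Uniform log-Sobolev inequalities for mean field particles beyond flat-convexity.
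arXiv:2409.17901.

\bibitem{OpenAI} OpenAI.
Exponential decay in two-dimensional classical $O(n)$ models.
Preprint, \texttt{github.com/openai/math}, September 2026.

\bibitem{SSZZ} H.~Shen, S.~A. Smith, R.~Zhu and X.~Zhu.
Large $N$ limit of the $O(N)$ linear sigma model via stochastic quantization.
\emph{Ann. Probab.}, 50(1):131--202, 2022.

\bibitem{Wang} S.~Wang.
Uniform log-Sobolev inequalities for mean field particles with flat-convex
energy. arXiv:2408.03283.

\end{thebibliography}

\end{document}
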